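\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A Malmquist theorem for second order difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an arbitrary rational function of three variables. We prove that if
\[
f(z+1)=R\bigl(z,f(z-1),f(z)\bigr)
\]
has a meromorphic solution $f$ of hyper-order $<1$, or merely of subexponential growth, then either $f$ satisfies a first order algebraic difference equation, or $R$ has degree one in $f(z-1)$ and the degrees of the iterates of the equation grow at most quadratically. Thus one nondegenerate solution of finite order forces a second order equation to be reversible and to have zero algebraic entropy. The growth condition is sharp. The main new tool is a second main theorem for solutions whose characteristic functions define a class of self-intersection zero.
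\end{abstract}

\maketitle

\section{Introduction}

A single transcendental meromorphic solution can dictate the form of a differential equation. Malmquist \cite{Ma} proved that if $f'=R(z,f)$, with $R$ rational, has such a solution, then it is a Riccati equation. Steinmetz \cite{St} obtained the corresponding list for $(f')^n=R(z,f)$.

Difference equations have many more meromorphic solutions, and a growth condition is needed. Yanagihara \cite{Ya} showed that a transcendental solution of finite order forces
\begin{equation}\label{first}
f(z+1)=R(z,f(z))
\end{equation}
to have degree one in $f(z)$. Korhonen and Zhang \cite{KZ,ZK} classified the equations $f(z+1)^n=R(z,f(z))$, and so found the analogue of Steinmetz' list.

Ablowitz, Halburd and Herbst \cite{AHH} proposed the existence of sufficiently many finite-order solutions as the Painlev\'e property for difference equations. The proposal is aimed above all at order two, where the discrete Painlev\'e equations appear. Halburd and Korhonen \cite{HK} confirmed it for
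\begin{equation}\label{hk}
f(z+1)+f(z-1)=R(z,f(z)).
\end{equation}
They showed that an admissible solution of finite order either satisfies a difference Riccati equation or reduces \eqref{hk} to one of a short list of Painlev\'e type, linear and linearizable equations. Hyper-order $<1$ is enough \cite{HKT}. Equation \eqref{hk} is reversible by its very form, that is, it can be solved rationally for $f(z-1)$. The second order counterpart of \eqref{first} is instead the general equation
\begin{equation}\label{second}
f(z+1)=R\bigl(z,f(z-1),f(z)\bigr),\qquad R\in\C(z,x,y).
\end{equation}

In this paper we prove the Malmquist theorem for \eqref{second}, with no assumption on $R$. We show that if \eqref{second} has a meromorphic solution of hyper-order $<1$, then either this solution satisfies a first order algebraic difference equation, or \eqref{second} has the form
\begin{equation}\label{mobius}
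f(z+1)=\frac{A(z,f(z))f(z-1)+B(z,f(z))}{C(z,f(z))f(z-1)+D(z,f(z))}
\end{equation}
with polynomials $A,B,C,D$, and its degree growth is at most quadratic. In particular its algebraic entropy \cite{BV} is zero.

The difficulty lies in reversibility. Yanagihara's theorem follows by comparing characteristic functions. In order two, such comparisons leave open the equations whose degree growth rate equals their topological degree, for example
\begin{equation}\label{example}
f(z+1)=f(z)^2+f(z-1)^2 ,
\end{equation}
where both are $2$. Maps of this kind need not preserve a fibration, or even a foliation \cite{KPR}, so they cannot in general be reduced to order one. To exclude them we need a second main theorem on surfaces. Such a theorem is conjectural for general entire curves. We prove the required case (Theorem~\ref{smt}) and then use it to analyse the points through which the solution passes frequently.

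Several ideas come from earlier work. We use the space of classes studied by Boucksom, Favre and Jonsson \cite{BFJ} and by Cantat \cite{Ca}. Regarding limits of characteristic functions as heights is part of the theory of globally valued fields \cite{GVF}. The tautological inequality, and the blow-up argument in Lemma~\ref{Gneg}, are due to McQuillan \cite{Mc}, who proved a second main theorem for leaves of foliations on surfaces. Our use of Siu's bigness criterion follows its use for heights by Yuan \cite{Yu}. For algebraic curves, an inequality of Miyaoka \cite{Mi} plays the role of Theorem~\ref{smt}.

Section~\ref{prelim} fixes notation and quotes the results we need. Section~\ref{main} contains the main theorem and some examples. The proof occupies Sections~\ref{class}--\ref{finite}.

\section{Preliminaries}\label{prelim}

We use the standard notation of Nevanlinna theory \cite{GO} and write $\overline f=f(z+1)$ and $\underline f=f(z-1)$. For a nonzero meromorphic function $g$ and a nonconstant holomorphic curve $G$ in projective space,
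\begin{gather}
m(r,g'/g)=O\bigl(\log^+T(r+1,g)+\log r\bigr),\label{ldl}\\
(1+o(1))\,T(r-1,G)\le T(r,\overline G)\le(1+o(1))\,T(r+1,G),\label{shift}
\end{gather}
with no exceptional set. The second estimate follows from the Ahlfors--Shimizu formula and the inclusion of discs.

Let $k=\C(z)$ and let $\Bbbk$ be its algebraic closure. As an abstract field $\Bbbk$ is isomorphic to $\C$, so algebraic results on complex surfaces apply over $\Bbbk$. Let $\LL$ be the function field of $\PP^2_\Bbbk$. A \emph{model} is a surface obtained from $\PP^2_\Bbbk$ by finitely many point blow-ups. Every model is dominated by one defined over $k$.

We identify points of different models that have the same local ring, and prime divisors $E$ that have the same valuation $\ord_E$. We write $q\ge p$, and say that $q$ is \emph{above} $p$, if $q$ equals $p$ or is infinitely near to it. We write $q\to p$ if $q$ lies on the strict transform of the exceptional curve $\widehat E_p$ of $p$.

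A \emph{Cartier class} is a real divisor class on a model, identified with its pull-backs. The line class $H$ and the total exceptional classes $E_p$ form an orthogonal basis, with $H^2=1$ and $E_p^2=-1$. Here $E_p$ is the class of the maximal ideal $\mm_p$. For $g\in\LL\setminus\Bbbk$, let $\Phi_g$ be the class of $g^*\OO(1)$. Let $\mathcal Z$ be the Hilbert space of square-summable combinations of $H$ and the $E_p$. A class is \emph{nef} if it is nonnegative on effective Cartier classes. The following facts are in \cite{BFJ}.

Every linear form on Cartier classes that is nonnegative on effective ones is given by a nef class $\gamma\in\mathcal Z$. If $\gamma\cdot H=1$, then
\begin{equation}\label{prox}
\gamma=H-\sum_pm_pE_p,\qquad \gamma^2\ge0,\qquad m_p\ge\sum_{q\to p}m_q\ge0 .
\end{equation}
The points with $m_p>0$ are the \emph{base points} of $\gamma$. The truncation $\gamma_X$ of $\gamma$ to a model $X$ is nef, and $\gamma_X\to\gamma$ as $X$ increases. The Hodge index theorem holds in $\mathcal Z$. Thus two nonzero nef classes are orthogonal only if they are proportional, and nef classes satisfy
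\begin{equation}\label{hodge}
(x\cdot y)^2\ge x^2y^2,\qquad \alpha^2\,(x\cdot y)\le2(x\cdot\alpha)(y\cdot\alpha).
\end{equation}

Let $\sigma$ be an endomorphism of $\LL$ that restricts to an automorphism of $\Bbbk$, and put $d=[\LL:\sigma\LL]$. For every model $X$ it is induced by a morphism $F:Y\to X$ from some model $Y$. This morphism is only semilinear over $\Bbbk$, which does not affect intersection numbers or canonical classes. Pull-back is a bounded operator $\sigma^*$ on $\mathcal Z$. It preserves nef classes and integral Cartier classes, and $\sigma^*x\cdot\sigma^*y=d\,(x\cdot y)$. For a prime divisor $E'$, the divisor $E=F(E')$ and the ramification index $e$ are defined by $\ord_{E'}\circ\,\sigma=e\ord_E$. If $\rho$ denotes the residue degree, then $\sum e\rho=d$, summed over the preimages of $E$.

We also use the following theorems.
\begin{itemize}
\item[(A)] If $A_1,A_2$ are nef classes on a projective variety of dimension $m$ and $A_1^m>mA_1^{m-1}A_2$, then $A_1-A_2$ is big (Siu; see \cite[Theorem 2.2.15]{La}).
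\item[(B)] Harder--Narasimhan filtrations exist for slopes with respect to any nef real class on a surface, and tensor products of semistable bundles are semistable \cite{GKP}. Hence $\mu_{\min}(\mathrm{Sym}^m\mathcal V)\ge m\,\mu_{\min}(\mathcal V)$.
\item[(C)] A foliation by curves on a complex projective threefold can be transformed by weighted blow-ups so that, outside finitely many points, the threefold is smooth and a local generator has non-nilpotent linear part at each of its zeros \cite{MP}; see also \cite[Theorem A]{RR}. On surfaces, point blow-ups achieve this everywhere (Seidenberg; see \cite[Chapter 1]{Br}).
\item[(D)] A reduced foliation on a projective surface whose canonical class is not pseudoeffective has a rational first integral (Miyaoka; see \cite[Chapter 7]{Br}).
\item[(E)] A smooth projective variety over $\Bbbk$ with an everywhere regular derivation extending $d/dz$ is isomorphic to $Y_0\otimes_\C\Bbbk$ for a complex variety $Y_0$ \cite{Bu}.
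\end{itemize}

\section{Extension of the difference Malmquist theorem to order two}\label{main}

We state the theorem for systems
\begin{equation}\label{system}
\overline f_1=R_1(z,f_1,f_2),\qquad \overline f_2=R_2(z,f_1,f_2),
\end{equation}
where $R_1,R_2$ are rational in all arguments. Let $d_n$ be the degree of the map of $\PP^2_k$ that expresses $f_1(z+n),f_2(z+n)$ in terms of $f_1,f_2$.

\begin{theorem}\label{thm}
Suppose that \eqref{system} has a meromorphic solution such that $f_1,f_2$ are algebraically independent over $\C(z)$ and
\begin{equation}\label{growth}
\liminf_{r\to\infty}\frac{\log\bigl(T(r,f_1)+T(r,f_2)\bigr)}{r}=0 .
\end{equation}
Then $(R_1,R_2)$ is a birational map of the plane over $\C(z)$, and $d_n\le1+(d_1-1)n^2$ for all $n\ge1$.
\end{theorem}

Take $f_1=\underline f$ and $f_2=f$. The resulting map $(x,y)\mapsto(y,R(z,x,y))$ has topological degree $\deg_xR$, so \eqref{shift} gives the result announced in the introduction.

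\begin{corollary}\label{cor}
Let $f$ be a meromorphic solution of \eqref{second} such that $\liminf_{r\to\infty}r^{-1}\log T(r,f)=0$; for example, let $f$ have hyper-order $<1$. Then either $P(z,f,\overline f)=0$ for some nonzero polynomial $P$, or \eqref{second} is of the form \eqref{mobius} with $AD-BC\ne0$, and $d_n\le1+(d_1-1)n^2$.
\end{corollary}

Maps with zero entropy are well understood. With constant coefficients, the map in Theorem~\ref{thm} preserves a pencil of rational or elliptic curves, or has an iterate conjugate to an automorphism isotopic to the identity \cite{DF}. Non-autonomous maps with quadratic degree growth and a space of initial conditions were identified with the discrete Painlev\'e equations by Mase \cite{Mase}.

Both alternatives in Corollary~\ref{cor} are needed, and the growth condition is sharp. The Barnes function $G$ solves $\overline f\,\underline f=(z-1)f^2$. It satisfies no first order equation, since $G$ has order two and $\overline G/G=\Gamma$ is transcendental of order one. On the other hand, the irreversible equation
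\[
\overline f=f\,\underline f^{\,2}
\]
has the finite-order solution $(1+e^{\pi iz})/(1-e^{\pi iz})$, which satisfies $\overline ff=1$. It also has the solution $f=\exp(2^z+e^{\pi iz})$, for which $\log T(r,f)=O(r)$. Here $f\overline f=\exp(3\cdot2^z)$ and $\overline f/f^2=\exp(-3e^{\pi iz})$ are algebraically independent over $\C(z)$ by Borel's theorem.

Theorem~\ref{thm} gives necessary conditions. We do not prove a converse, and we do not treat transcendental coefficients or equations of higher degree in $\overline f$.

In Section~\ref{class} we attach a class $\gamma$ to the solution and obtain the degree bound for birational systems. This is the easy part. We then assume that the system is not birational and prove the second main theorem in Section~\ref{smtsec}. Section~\ref{infinite} shows that $\gamma$ cannot have infinitely many base points, and Section~\ref{finite} that it cannot have finitely many.

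\section{Restrictions on the characteristic functions of \eqref{system}}\label{class}

Let $L=k(f_1,f_2)$ and $\LL=L\otimes_k\Bbbk$, with $f_1,f_2$ as affine coordinates on $\PP^2$. The shift $\sigma g=\overline g$ maps $L$ into itself. Extend it to $\LL$ by choosing an automorphism of $\Bbbk$ that extends $z\mapsto z+1$. The system is birational if and only if $d=[L:\sigma L]$ equals $1$.

Let $T(r)$ be the characteristic of the curve $(1:f_1:f_2)$, so that $\log r=o(T(r))$. By \eqref{growth} there are $r_j\ge j^2$ such that
\begin{equation}\label{rj}
T(r_j+j)\le2T(r_j).
\end{equation}
Fix a nonprincipal ultrafilter on the indices $j$.

Let $Z$ be a smooth projective $k$-variety whose function field is contained in $L_1=L(f_1',f_2')$. Extend $Z$ to a smooth projective family over the $z$-sphere, allowing singular fibres. The solution defines a Zariski dense entire curve in the total space. For a divisor $D$ on $Z$, extend $D$ arbitrarily and put
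\[
h(D)=\lim_j T(r_j,D)/T(r_j),
\]
where $T(r,D)$ is the characteristic of this curve with respect to $D$. The limit is finite by \eqref{ldl} and \eqref{rj}. Divisors contained in fibres contribute $O(\log r)$, so $h$ is well defined. By the first main theorem, $h$ is linear on divisor classes, compatible with pull-back, and nonnegative on effective classes.

Extend $h$ to models over $\Bbbk$ by averaging over the Galois group. We obtain a Galois invariant nef class $\gamma$ as in \eqref{prox}, with $\gamma\cdot D=h(D)$.

\begin{lemma}\label{basic}
We have $\gamma\cdot\sigma^*x=\gamma\cdot x$ for all $x\in\mathcal Z$. If $d=1$, then $d_n\le1+(d_1-1)n^2$. If $d>1$, then
\begin{equation}\label{iso}
\gamma^2=0,\qquad\sigma^*\gamma=d\gamma .
\end{equation}
\end{lemma}

\begin{proof}
For the first claim it suffices to consider a very ample class over $k$. It is given by a curve $G$ with coordinates in $L$, so $T(r,G)=O(T(r))$. Since $T(r,G)$ is convex in $\log r$, \eqref{rj} gives
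\[
T(r_j+1,G)-T(r_j-1,G)=O(T(r_j)/j).
\]
Now apply \eqref{shift}.

Put $H_n=\sigma^{n*}H$. Then $\gamma\cdot H_n=1$, $H_n^2=d^n$ and $H\cdot H_n=d_n$. Let $d=1$. On $\gamma^\perp$ the function $|x|=\sqrt{-x^2}$ is a seminorm preserved by $\sigma^*$. Hence $|H_n-H|\le n|H_1-H|$, that is, $2d_n-2\le n^2(2d_1-2)$.

Let $d>1$. By \eqref{hodge}, $d^n\gamma^2\le1$ for all $n$, so $\gamma^2=0$. Then $\gamma\cdot\sigma^*\gamma=0$, so $\sigma^*\gamma$ is a multiple of $\gamma$. The factor is $d$, because $\sigma^*\gamma\cdot H_1=d$.
\end{proof}

\emph{From now on we assume that $d>1$, and we look for a contradiction.}

\begin{lemma}\label{nopencil}
\textup{(i)} If $g\in L\setminus k$ and $\sigma g\in k(g)$, then $\sigma g$ has degree one in $g$.

\textup{(ii)} If $D$ is a divisor on a model and $h^0(D)\ge2$, then $\gamma\cdot D>0$.
\end{lemma}

\begin{proof}
Part (i) is Yanagihara's argument. If the degree were $m\ge2$, then $mT(r,g)\le(1+o(1))T(r+1,g)$. So $T(r,g)$ would be bounded below by an exponential, contrary to $T(r,g)=O(T(r))$ and \eqref{growth}.

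If (ii) fails, then $\gamma\cdot\Phi_g=0$ for some $g$, and $\gamma$ is proportional to $\Phi_g$. The functions with this property form, together with $\Bbbk$, the algebraic closure of $\Bbbk(g)$ in $\LL$. This field is stable under $\sigma$ and under the Galois group. By the L\"uroth--Gordan theorem it meets $L$ in a field $k(g_0)$ with $g_0\notin k$. By \eqref{iso}, $\sigma g_0$ has degree $d$ in $g_0$. This contradicts (i).
\end{proof}

\section{A second main theorem for \eqref{system}}\label{smtsec}

\begin{theorem}\label{smt}
Every model $X$ satisfies $\gamma\cdot K_X\le0$. Equivalently, $\sum_pm_p\le3$.
\end{theorem}

The number $\gamma\cdot K_X$ equals $-3+\sum m_p$, summed over the points blown up in $X$. It increases with $X$, so it suffices to treat a cofinal family of models.

\subsection{An inequality for degrees}
Let $X$ be a model over $k$. The sheaf $\Omega_X$ of differentials over $\C$ has rank three, contains $dz$, and has determinant $K_X$. Differentiation defines an $L$-linear map
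\[
\ev:\Omega_{L/\C}\to L_1,\qquad \ev(dg)=g'.
\]
Let $\mathcal Q$ be the image under $\ev$ of the pull-back of $\Omega_X$ to a model $X'$, chosen high enough for this image to be locally free. We write $\deg\mathcal V=\gamma\cdot c_1(\mathcal V)$.

\begin{lemma}\label{slope}
We have $\deg\mathcal Q\le0$.
\end{lemma}

\begin{proof}
On a suitable variety with function field $L_1$, the functions $\ev(\Omega_X)$ generate an invertible fractional ideal $\OO(\Xi)$. We first recall the tautological inequality
\begin{equation}\label{taut}
h(\Xi)\le0 .
\end{equation}
Let $\phi$ be our entire curve in the threefold $\mathcal X$ that extends $X$. Then $\Xi$ is the pull-back of the divisor at infinity of $\PP(T\mathcal X\oplus\OO)$. The curve $\phi'$ does not meet this divisor. Its proximity function is the mean of $\log^+\|\phi'\|$, up to $O(1)$, and this is $O(\log T(r+1)+\log r)$ by \eqref{ldl}. So \eqref{taut} follows from \eqref{rj}.

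Suppose that $\deg\mathcal Q>0$. Among the locally free subsheaves of positive degree of the pull-backs of $\mathcal Q$ to models over $k$, choose one, $\mathcal V$, of least rank. On every higher model, each nonzero torsion-free quotient of $\mathcal V$ has degree at least $\deg\mathcal V$. Hence $\mu_{\min}(\mathcal V)\ge\mu:=\deg\mathcal V/3>0$ there. The same holds over $\Bbbk$, since Harder--Narasimhan filtrations are Galois invariant.

The inclusion $\mathcal V\subset L_1$ defines an $L_1$-point of the bundle $\PP(\mathcal V)$ of rank one quotients. Let $W$ be its closure and let $\xi=\OO_W(1)$. The fractional ideal generated by $\mathcal V$ lies in $\OO(\Xi)$, so $h(\xi)\le0$. After further blow-ups we may assume that $\mathcal V$ lives on $X'$ and that $W$ is flat over $X'$. Let $n$ be the dimension of the fibres and $w$ their degree.

For large $m$, the direct image of $\OO_W(m)$ is a quotient of $\mathrm{Sym}^m\mathcal V$, so its slope is at least $m\mu$ by (B). Its rank is $wm^n/n!+O(m^{n-1})$, and its degree is $(\xi^{n+1}\cdot\gamma_{X'})m^{n+1}/(n+1)!+O(m^n)$. Therefore
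\[
\xi^{n+1}\cdot\gamma_{X'}\ge(n+1)w\mu .
\]

Choose $A$ ample on $X'$ such that $\xi+A$ is nef. For a model $Y$ over $k$ above $X'$, and $t>0$, consider on $W\times_{X'}Y$ the nef classes
\[
A_1=\xi+A+t\gamma_Y,\qquad A_2=A+\tfrac12\mu H .
\]
The projection formula gives
\begin{align*}
A_1^{n+2}&\ge(n+2)t\,(\xi+A)^{n+1}\gamma_Y\ge(n+2)(n+1)tw\,(\mu+A\cdot\gamma),\\
A_1^{n+1}A_2&=(\xi+A)^{n+1}A_2+(n+1)tw\,(\tfrac12\mu+A\cdot\gamma).
\end{align*}
By (A), there is a $t$ \emph{independent of $Y$} such that $\xi+t\gamma_Y-\frac12\mu H$ is big. Applying $h$ gives
\[
0\le h(\xi)+t\gamma_Y^2-\tfrac12\mu .
\]
As $Y$ increases, $\gamma_Y^2\to\gamma^2=0$. Hence $h(\xi)>0$, a contradiction.
\end{proof}

Let $\mathcal N=\ker\ev$ and $\nu=\dim_L\mathcal N$. Since $\ev(dz)=1$, we have $\nu\le2$. If $\nu=0$, then $\deg\mathcal Q=\gamma\cdot K_X$, and Theorem~\ref{smt} follows.

\subsection{Solutions that satisfy a differential relation}
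If $\nu=2$, then $\zeta=d/dz$ is a derivation of $L$. If $\nu=1$, let $\zeta$ be a nonzero derivation of $L$ that annihilates $\mathcal N$ and $dz$. In both cases extend $\zeta$ to $\LL$. The shift commutes with $\ev$, so
\begin{equation}\label{inv}
\zeta\circ\sigma^n=a_n\,\sigma^n\circ\zeta,\qquad a_n\in L^* .
\end{equation}

Let $\OO(\Lambda_X)$ be the fractional ideal generated by $\zeta\OO_X$, regarded as a Cartier class. The class $\Lambda_X$ increases with $X$. For $X$ over $k$, the sheaf $\OO(\Lambda_X)$ is a quotient of $\mathcal Q$. The kernel is zero if $\nu=2$. If $\nu=1$, it is a line bundle with the nonzero section $\ev(dz)$. So Lemma~\ref{slope} gives, for every model,
\begin{equation}\label{Lambda}
\gamma\cdot\Lambda_X\le0 .
\end{equation}

Write locally $\zeta=u^{-1}\partial$, where $\partial\OO_X$ generates an ideal $I\subset\OO_X$ with isolated zeros. These zeros are the \emph{singular points}. The functions $u$ define a divisor $G_X$, and $\Lambda_X$ is $G_X$ minus the class of $I$. At a singular point $p$, the derivation $\partial$ acts $\Bbbk$-linearly on $\mm_p/\mm_p^2$. We call $X$ \emph{reduced} if at each singular point the eigenvalues can be ordered so that $\lambda_2\ne0$ and $\lambda_1/\lambda_2\notin\mathbb Q_{>0}$.

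Substituting $y=xy_1$ gives the usual rules for blowing up a point $p$. The action of $\partial$ on $\Bbbk$ does not affect the eigenvalues.
\begin{itemize}
\item If $p$ is singular and $\lambda_1\ne\lambda_2$, then $G_X$ is unchanged and $\widehat E_p$ is invariant. It contains two singular points, in the two eigendirections, with eigenvalues $(\lambda_1,\lambda_2-\lambda_1)$ and $(\lambda_1-\lambda_2,\lambda_2)$.
\item If $p$ is singular and $\lambda_1=\lambda_2\ne0$, then $\widehat E_p$ contains at most one singular point, with eigenvalues $(\lambda_1,0)$.
\item If $p$ is nonsingular and $\partial\mm_p\subset\mm_p$, then $G_X$ is unchanged and no singular point appears. If $\partial\mm_p\not\subset\mm_p$, then $G_X$ increases by $E_p$, and one singular point appears, with ratio $-1$.
\end{itemize}
By (C), some model has no nilpotent singular point. For $\nu=2$ we apply (C) to $\mathcal X$ and pass to the generic fibre. The Euclidean algorithm then produces a reduced model $X$. Every model $Y$ above $X$ is reduced, and $G_Y\ge G_X$.

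\begin{lemma}\label{Gneg}
If $X$ is reduced, then $\gamma\cdot G_X\le0$.
\end{lemma}

\begin{proof}
Let $X_0=X$, and let $X_{n+1}$ be the blow-up of all singular points of $X_n$. Then $G_{X_n}=G_X$. At a singular point with two nonzero eigenvalues, $I=\mm$. If one eigenvalue vanishes, solving term by term gives formal coordinates in which $\partial x\in\mm^2$ and $\partial y/y$ is a unit. Then $I=(y,x^\kappa)$, and the same $\kappa$ occurs at the unique point of this type on the exceptional curve. So $I\supset\mm^\kappa$ at all singular points of all $X_n$, for a fixed $\kappa$. By \eqref{Lambda},
\[
\gamma\cdot G_X\le\kappa s_n,\qquad s_n=\sum_{p\in\mathrm{Sing}\,X_n}m_p .
\]

For $n\ge1$, each singular point of $X_n$ lies on two exceptional curves of $X_n\to X$, except for two points above each singular point of $X$, which lie on one. Let $s_n'$ be the contribution of these exceptions to $s_n$. Then $s_n'\to0$, because $\sum m_p^2<\infty$. Summing \eqref{prox} gives
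\[
\sum_{i=0}^{n-1}s_i\ge\sum_{i=1}^n(2s_i-s_i').
\]
Hence $\sum_{i\le n}s_i=o(n)$, and $\liminf s_n=0$.
\end{proof}

\begin{lemma}\label{nofirst}
Theorem~\ref{smt} holds if $\nu=2$, and also if $\nu=1$ and $\ker\zeta=\Bbbk$.
\end{lemma}

\begin{proof}
Let $X$ be reduced. The divisor $G_X$ is pseudoeffective: by (D) if $\nu=1$, and because $\zeta z=1$ makes it effective if $\nu=2$. Let $G_X=P+N$ be its Zariski decomposition. By Lemma~\ref{Gneg}, $\gamma\cdot P=\gamma\cdot N=0$, so $P=c\gamma$ with $c\ge0$.

We claim that $c=0$. Let $\lambda(E)$ be the order of the pole of $\zeta$ along a prime divisor $E$. Since $X$ is reduced, $\lambda(E)\ge\ord_EG_X$. If $E=F^n(E')$ with ramification index $e$, then \eqref{inv} gives $e\lambda(E)\le\lambda(E')+\ord_{E'}a_n$. Summing over the curves $E'\subset\PP^2$, weighted by their degrees, we obtain
\[
c\,d^n=\sigma^{n*}P\cdot H\le\sigma^{n*}G_X\cdot H\le G_{\PP^2}\cdot H .
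\]
This holds for all $n$, so $c=0$.

Thus $m(G_X-N)=\dv b$ for some $m\ge1$ and $b\in\LL^*$. If $\nu=2$, then $G_X=N$ and we take $b=1$. Let $Y'$ be the normalization of $X$ in $\LL(b^{1/m})$. It is \'etale over $X\setminus N$, and $\zeta_1=b^{1/m}\zeta$ is regular there.

The preimage of $N$ is negative definite. Contract it to a normal algebraic space \cite{Ar}; by normality, $\zeta_1$ is regular on the result. Now resolve the singularities by Zariski's process of blowing up singular points and normalizing. In characteristic zero, a derivation preserves the maximal ideal of an isolated singular point and extends to the normalization \cite{Se1,Se2}. So we obtain a smooth proper, hence projective, surface $Y$ on which $\zeta_1$ is regular, and which agrees with $Y'$ over $X\setminus N$.

We claim that $-K_Y$ is effective. If $\nu=1$, then $\zeta_1$ is a global vector field without nonconstant first integrals. By Rosenlicht's theorem, $\mathrm{Aut}^0(Y)$ has a dense orbit. So there are two global vector fields with nonzero exterior product.

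If $\nu=2$, then by (E) we have $Y=Y_0\otimes\Bbbk$ and $\zeta_1-d/dz\in H^0(T_{Y_0})\otimes\Bbbk$. Every rational function on $Y_0$ invariant under $\mathrm{Aut}^0(Y_0)$ is therefore killed by $\zeta_1$. But the constants of $d/dz$ in $\LL$ are the complex numbers. So again there is a dense orbit, and the claim follows.

Finally, take a common resolution of $Y$ and $Y'$. On it the pull-backs of $K_Y$ and $K_X$ differ by curves lying over $N$. The pull-back of $\gamma_X$ is nef and is orthogonal to these curves. Hence $\gamma\cdot K_X\le0$.
\end{proof}

\subsection{The case of a first integral}
It remains to treat $\nu=1$ with $\ker\zeta\ne\Bbbk$. By the L\"uroth--Gordan theorem, $L\cap\ker\zeta=k(g)$ for some $g\notin k$. Then $\mathcal N$ is spanned by $\omega=dg-g'dz$, and $g'\in L$.

By \eqref{inv} and Lemma~\ref{nopencil}(i), $\sigma g$ is a M\"obius transform of $g$ over $k$. Differentiating shows that $\sigma$ maps $k(g,g')$ \emph{onto} itself. If this field had finite index in $L$, then $d=1$. So $g'$ is algebraic over $k(g)$, and hence $g'\in k(g)$. By Malmquist's theorem, $g$ satisfies a Riccati equation $g'=b(z,g)$. This equation has at most two solutions in $\PP^1(\Bbbk)$, since the cross-ratio of four solutions is constant and $g$ is transcendental.

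The form $\omega=dg-b\,dz$ spans a subbundle $\OO(-2)$ of $\Omega_{\PP^1_k/\C}$. Take $X'$ so high that $g$ is a morphism on it. The pull-back of a local generator does not vanish along a curve on which $g$ is nonconstant. Along a component $E$ of a fibre $g=c$, we write $\omega=d(g-c)-(b-c')dz$, using $1/g$ if $c=\infty$. This shows that it vanishes only if $c$ solves the Riccati equation, and then to order less than $\ord_E(g-c)$. So its zero divisor is contained in two fibres, and
\[
\deg(\mathcal N\cap\Omega_{X'})\le-2\,\gamma\cdot\Phi_g+2\,\gamma\cdot\Phi_g=0 .
\]
The pull-back of $\Omega_X$ is an extension of $\mathcal Q$ by a subsheaf of $\mathcal N\cap\Omega_{X'}$. Lemma~\ref{slope} now gives $\gamma\cdot K_X\le0$. This proves Theorem~\ref{smt}.

\section{System \eqref{system} with infinitely many base points}\label{infinite}

In this section we assume that $\gamma$ has infinitely many base points. We show that they all lie at crossings of one fixed curve and its transforms, and then that this is incompatible with \eqref{iso}.

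\subsection{An inequality for multiplicities}
Call a set $S$ of base points \emph{closed} if it contains every base point above any of its members. Put
\[
a(S)=\sum_{p\in S}m_p,\qquad \delta(S)=\sum_{p\in S}m_p^2 .
\]

\begin{lemma}\label{tail}
There is a constant $C\ge1$ such that $a(S)^2\le C\delta(S)$ for every closed set $S$.
\end{lemma}

\begin{proof}
By approximation we may assume that $S$ is nonempty and omits only finitely many base points. Let $X$ be the blow-up of the omitted points, and write $a=a(S)$ and $\delta=\delta(S)$. Since $a\le3$, we may assume that $\delta$ is small. Put
\[
\tau=\sum_{p\in S}m_pE_p,\qquad\alpha=\gamma_X=\gamma+\tau .
\]
Then $\alpha$ is nef and $\alpha^2=\delta$. By Theorem~\ref{smt}, $K_X\cdot\alpha\le-a$. So for $t=a/(2\delta)$ the class $K_X+t\alpha$ is negative on $\alpha$, and it is not pseudoeffective.

Contract successively the $(-1)$-curves on which this class is negative. The image of $\alpha$ stays nef, and the image of $K_X+t\alpha$ stays non-pseudoeffective. By the cone theorem, we arrive at a fibre of a ruling, or a line in $\PP^2$, on which the class is negative. Its pull-back $\Phi$ is a nef integral class with $h^0(\Phi)\ge2$, and
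\begin{equation}\label{small}
0<\gamma\cdot\Phi=\alpha\cdot\Phi\le3/t=6\delta/a\le6\sqrt\delta .
\end{equation}

By \eqref{iso} and the boundedness of $\sigma^*$,
\[
\alpha\cdot\sigma^*\alpha=(d+1)\delta+\tau\cdot\sigma^*\tau\le C_1\delta
\]
for a constant $C_1$. Apply the second inequality in \eqref{hodge}, first with $\sigma^*\alpha$ in place of $\alpha$ and then with $\alpha$. This gives $\sigma^*\Phi\cdot\alpha\le2C_1\,\Phi\cdot\alpha$, and
\[
\Phi\cdot\sigma^*\Phi\le4C_1(\Phi\cdot\alpha)^2/\delta\le144\,C_1\delta/a^2 .
\]

Suppose that $a^2>144C_1\delta$. Then the integer $\Phi\cdot\sigma^*\Phi$ is zero, so $\sigma^*\Phi$ is proportional to $\Phi$. Intersecting with $\gamma$ gives $\sigma^*\Phi=\Phi$. Any two nef classes fixed by $\sigma^*$ are orthogonal, because $d>1$, and hence proportional. So $\Phi$ is a positive integer multiple of a class $\Phi_0$ that does not depend on $S$. This contradicts \eqref{small} as soon as $6\sqrt\delta<\gamma\cdot\Phi_0$.
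\end{proof}

\subsection{The position of the base points}
Put $\tau_p=\sum_{q\ge p}m_qE_q$. Suppose that $F^n:Y\dashrightarrow X$ is regular at $q$ and that $F^n(q)=p$. Write $\gamma=\gamma_X-\sum_{p'\in X}\tau_{p'}$ and use \eqref{iso}. We find that
\begin{equation}\label{local}
d^n\tau_q\text{ is the part of }\sigma^{n*}\tau_p\text{ that lies above }q .
\end{equation}

Fix $n$ with $d^n>C^2$. Call a model $X$ \emph{prepared} if its normalization $Y'$ in the extension $\sigma^n:\LL\to\LL$ dominates $\PP^2$, and the branch curve $B_X$ of $Y'\to X$ has simple normal crossings. Prepared models exist by flattening and resolution. A blow-up of a prepared model is prepared, and its branch curve lies in the total transform of $B_X$.

\begin{lemma}\label{nodes}
Every base point on a prepared model $X$ is a node of $B_X$.
\end{lemma}

\begin{proof}
Suppose that a base point $p\in X$ is not a node. By Abhyankar's lemma, its preimages $q_i$ are smooth points of $Y'$, at which the map has the form $(x,y)\mapsto(x^{e_i},y)$. Let $S$ be the set of base points above the $q_i$. The class of the ideal $(x^{e_i},y)$ is a sum of $e_i$ distinct classes $E_q$ with $q\ge q_i$. Hence
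\[
m_p=\gamma\cdot\sigma^{n*}E_p\le a(S).
\]

Let $S_p$ be the set of base points above $p$. Taking self-intersections in \eqref{local} gives $\delta(S)=d^{-n}\delta(S_p)$. Also $\delta(S_p)\le m_pa(S_p)$, so Lemma~\ref{tail} gives $a(S_p)\le Cm_p$ and $\delta(S_p)\le Cm_p^2$. Applying Lemma~\ref{tail} to $S$, we get $m_p^2\le C^2d^{-n}m_p^2$. This contradicts the choice of $n$.
\end{proof}

Fix a prepared model $X$. Every base point above $X$ is obtained by successively blowing up nodes of the total transform of $B_X$. At such a point $p$, choose equations $x_p,y_p$ of the two branches. We choose them to be Laurent monomials in the equations at the node of $X$ below $p$. A \emph{monomial valuation} at $p$ is given by positive weights on $x_p$ and $y_p$. It is \emph{irrational} if the ratio of the weights is irrational.

\begin{lemma}\label{rigid}
Let $p_1<p_2<\cdots$ be successive base points above $X$, and let $l\ge1$. It is impossible that, for every $j$, the monomial valuations $v$ at $p_j$ with $v\circ\sigma^l=v$ include an irrational one or two non-proportional ones.
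\end{lemma}

\begin{proof}
Suppose that they do. A curve other than the two branches passes through only finitely many $p_j$, since the sum of its intersection numbers with the branches drops at each blow-up. So for $g\in\LL^*$ and large $j$, the quotient $\sigma^lg/g$ is a unit times a Laurent monomial at $p_j$. The given valuations vanish on this quotient, so it is a unit.

Apply this to $x_{p_1}$, to $y_{p_1}$, and to generators of the coordinate ring of an affine neighbourhood of $p_1$. For large $j$ we find that $F^l$ is regular at $p_j$, fixes $p_j$, and multiplies $x_{p_j}$ and $y_{p_j}$ by units. So $F^l$ is \'etale at $p_j$. Now \eqref{local} gives $d^lm_{p_j}=m_{p_j}$, a contradiction.
\end{proof}

\subsection{Divisors that the solution meets frequently}
For a prime divisor $E$, let $E_Y$ be its class on a model $Y$ on which it is a curve, and put $c(E)=\inf_Y\gamma\cdot E_Y$. In particular,
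\[
c(\widehat E_p)=m_p-\sum_{q\to p}m_q .
\]

\begin{lemma}\label{mass}
If $F(E')=E$, then $c(E')=(\rho/d)\,c(E)$. If moreover $c(E)>0$, then $e=1$.
\end{lemma}

\begin{proof}
Let $Y$ and $Z$ be models containing $E'$ and $E$. Since $\sigma^*\gamma_Z$ is nef, the projection formula gives $\sigma^*\gamma_Z\cdot E'_Y\ge\rho\,c(E)$. Letting $Z$ and then $Y$ increase gives $d\,c(E')\ge\rho\,c(E)$. On the other hand, $\gamma\cdot E_Z=\gamma\cdot\sigma^*E_Z\ge\sum e\,c(E')$, summed over the preimages of $E$. Since $\sum e\rho=d$, equality holds for each preimage.

For a morphism $F:Y\to Z$, the ramification formula gives
\[
\gamma\cdot K_Y\ge\gamma\cdot K_Z+(e-1)c(E').
\]
The supremum of $\gamma\cdot K_Z$ over all models is finite by Theorem~\ref{smt}. Hence $(e-1)c(E')=0$.
\end{proof}

\begin{lemma}\label{atoms}
The set $\mathcal A$ of divisors $E$ that are exceptional over $X$ and satisfy $c(E)>0$ is finite.
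\end{lemma}

\begin{proof}
We have $\sum_{\mathcal A}c(E)\le3$. By Lemma~\ref{mass}, $c(F(E))\ge c(E)$, and the values of $c$ on the preimages of $E$ add up to $c(E)$.

Let $E\in\mathcal A$ be non-periodic. Its successive generations of preimages are disjoint, and on each of them $c$ has sum $c(E)$. So they cannot all lie in $\mathcal A$. Hence $E=F^j(\Gamma)$ for a curve $\Gamma\subset X$ with $c(\Gamma)>0$, where $F(\Gamma),\dots,F^j(\Gamma)$ are distinct members of $\mathcal A$. The curve $\Gamma$ is one of the finitely many curves contracted by $F:X\dashrightarrow X$, and $j\le3/c(\Gamma)$. So there are finitely many such $E$. Similarly, a cycle that meets $\mathcal A$ but is not contained in it includes a contracted curve, so there are finitely many such cycles.

Let $\widehat E_p\in\mathcal A$. By Lemma~\ref{mass}, it is not a component of the branch curve. It is, however, a component of the total transform of $B_X$, which has normal crossings. So no point of $\widehat E_p$ is a node of the branch curve. By Lemma~\ref{nodes}, no base point lies strictly above $p$, and $m_p=c(\widehat E_p)$.

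The function $c$ is constant on a cycle. A cycle contained in $\mathcal A$ therefore gives a closed set of base points with equal multiplicities. By Lemma~\ref{tail}, its length is at most $C$.

If $\mathcal A$ were infinite, there would thus be an $l$ such that infinitely many $E\in\mathcal A$ are fixed by $F^l$. By Lemma~\ref{mass} they satisfy $\ord_E\circ\,\sigma^l=\ord_E$. The base points above $X$ form finitely many binary trees. By K\"onig's lemma there is a chain $p_1<p_2<\cdots$ with infinitely many of these $E$ centred at each $p_j$. Their valuations are monomial and pairwise non-proportional, contrary to Lemma~\ref{rigid}.
\end{proof}

\subsection{The infinite chains}
Enlarge $X$ so that $\mathcal A$ is empty. Then
\begin{equation}\label{equal}
m_p=\sum_{q\to p}m_q\qquad\text{for all }p\text{ above }X .
\end{equation}

Suppose that a model above $X$ contains $M$ base points. Take $t>0$ smaller than their multiplicities, and let $S=\{q:0<m_q\le t\}$. Above each of the $M$ points there is a maximal point $p$ with $m_p>t$. By \eqref{equal}, $a(S)\ge Mt$. Since $\delta(S)\le t\,a(S)$, Lemma~\ref{tail} gives $M\le C$.

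By \eqref{equal}, every base point has another one strictly above it. So after enlarging $X$ again, the base points above $X$ form finitely many disjoint infinite chains, and there is at least one chain.

Let the $i$th chain start at $p$. Give $x_p$ the weight $\sum m_q$, summed over the points of the chain that lie on the strict transform of $\{x_p=0\}$, and do likewise for $y_p$. By \eqref{equal} and induction, the resulting monomial valuation $v_i$ is centred at every point $q$ of the chain, and $v_i(\mm_q)=m_q$. It is irrational, since the Euclidean algorithm on its weights does not terminate. Checking on the basis $E_q$, we see that
\[
\gamma\cdot Z=\sum_iv_i(Z)
\]
for every divisor $Z$ that is exceptional over $X$.

Take $q$ far along the $i$th chain. None of the finitely many divisors $F(\Gamma)$, with $\Gamma\subset X$ contracted, is centred at $q$. Thus $\sigma^*E_q$ is exceptional over $X$, and
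\[
v_i(\mm_q)=m_q=\gamma\cdot\sigma^*E_q=\sum_j(v_j\circ\sigma)(E_q).
\]
For $q$ far enough, only those $j$ contribute for which $v_j\circ\sigma$ is centred at every point of the chain, that is, is proportional to $v_i$. So each $i$ has at least one such $j$. As there are finitely many indices, it has exactly one, and then $v_j\circ\sigma=v_i$.

Thus $\sigma$ permutes the $v_i$, and $v_1\circ\sigma^l=v_1$ for some $l\ge1$. This contradicts Lemma~\ref{rigid}. Hence $\gamma$ has only finitely many base points.

\section{System \eqref{system} with finitely many base points}\label{finite}

Now $\gamma$ is a Cartier class. Let $V$ be the smallest rational subspace of Cartier classes that contains $\gamma$. The kernel of $\sigma^*-d$ is rational and contains $\gamma$, so it contains $V$. For $x,y\in V$ we get $d^2\,x\cdot y=d\,x\cdot y$. So $V$ is totally isotropic, and it has dimension one by the Hodge index theorem. Hence a positive multiple $D$ of $\gamma$ is an integral class on some model.

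Contract $(-1)$-curves orthogonal to $D$ until none remains. Call the resulting smooth rational surface $X$; it need not dominate $\PP^2$. We have $D^2=0$, and $K_X\cdot D\le0$ by Theorem~\ref{smt}. By the Riemann--Roch theorem and Lemma~\ref{nopencil}(ii),
\[
1\ge h^0(mD)\ge1-\tfrac m2K_X\cdot D\qquad(m\ge1).
\]
So $K_X\cdot D=0$, and we may take $D$ effective. Each multiple of $D$ is the only effective divisor in its class. Therefore
\begin{equation}\label{total}
\sigma^*D=dD
\end{equation}
as divisors.

Every component $\Gamma$ of $D$ is orthogonal to $D$ and is not a $(-1)$-curve. If $\Gamma^2<0$, then $K_X\cdot\Gamma\ge0$ by adjunction. If $\Gamma^2=0$, then $\Gamma$ is proportional to $D$. Since $K_X\cdot D=0$, it follows that $K_X\cdot\Gamma=0$ for every component.

\subsection{An invariant two-form}
By Riemann--Roch, $h^0(K_X+D)\ge1$. So there is a rational two-form $\eta$ over $\Bbbk$ with $\dv\eta=D'-D$, where $D'\ge0$ and $\gamma\cdot D'=0$.

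Let $Y$ dominate $X$, with $F:Y\to X$ a morphism. The ramification divisor of $F$ is orthogonal to $\gamma$, because $\gamma\cdot K_Y=\gamma\cdot K_X=0$. So are $F^*D$, $F^*D'$, and the exceptional curves of $Y$ over $X$. Hence all zeros and poles of the function $\sigma\eta/\eta$ are orthogonal to $\gamma$. By Lemma~\ref{nopencil}(ii), this function lies in $\Bbbk$.

Put $A(E)=1+\ord_E\eta$. For $F(E')=E$ we obtain, using \eqref{total},
\begin{equation}\label{AD}
A(E')=e\,A(E),\qquad \ord_{E'}D=\frac ed\,\ord_ED .
\end{equation}
Let $\kappa$ be the infimum of $A(E)/\ord_ED$ over the divisors $E$ with $\ord_ED>0$. All poles of $\eta$ lie over $D$, so $\kappa$ is attained on any model on which $D+D'$ has normal crossings. Since $X$ is rational, $\eta$ has a pole, and $\kappa\le0$. By \eqref{AD}, $d\kappa\ge\kappa$. Hence $\kappa=0$, and $\eta$ has only simple poles on every model.

Let $\mathcal P=\{E:A(E)=0\}$. On a model with normal crossings, $\mathcal P$ consists of the components of the polar curve $\Delta$ of $\eta$ and the monomial divisors at the nodes of $\Delta$. So each set $\{E\in\mathcal P:\ord_ED\le M\}$ is finite. By \eqref{AD}, it contains all preimages of its members. It is therefore permuted by $F$, and $\ord_ED$ is constant along the cycles. Thus \emph{every $E\in\mathcal P$ has a unique preimage, with $e=d$ and $\rho=1$.}

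Choose the model so that $\Delta$ and the branch curve of $\sigma$ together have normal crossings. Suppose that $\Delta$ has a node. The monodromies $\theta_1,\theta_2$ around its two branches are commuting $d$-cycles, so $\theta_2$ is a power of $\theta_1$. Hence $\theta_1^i\theta_2=1$ for some $i\ge1$. The monomial divisor with weights $(i,1)$ is then unramified, although it belongs to $\mathcal P$. This is impossible, so $\Delta$ is smooth. The residue of $\eta$ on a component $E$ of $\Delta$ is therefore a nonzero regular one-form, and $E$ has positive genus.

\subsection{The invariant elliptic curve}
Since $E$ is not rational, it is a curve on $X$, and it is a component of $D$. From $K_X\cdot E=0$ and $E^2\le0$, adjunction shows that $E$ is smooth of genus one and $E^2=0$. So $E$ is proportional to $\gamma$, and $D$ is a multiple of $E$.

The unique preimage of $E$ has positive genus and belongs to $\mathcal P$, so it is $E$ itself. Since $\rho=1$, the map $F$ induces a $\sigma$-semilinear automorphism $\varphi$ of $E$. Let $q\in\mathrm{Pic}^0(E)$ be the class of $\OO_E(E)$. By \eqref{total},
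\[
\varphi^*q=d\,q .
\]

The $j$-invariant of $E$ is an algebraic function fixed by $\sigma$. Its minimal polynomial has periodic rational coefficients, so it is constant. Thus $\mathrm{Pic}^0(E)=J(\Bbbk)$ for a complex elliptic curve $J$, and $\varepsilon\,\sigma(q)=d\,q$ for an automorphism $\varepsilon$ of $J$.

Regard $q$ as a map to $J$ from a finite cover of the $z$-sphere. Its degree, divided by the degree of the cover, is unchanged by $\sigma$ and by $\varepsilon$. Multiplication by $d$ multiplies it by $d^2$. So $q$ is constant, and $(d-\varepsilon)q=0$. Hence $q$ has finite order, say $m$.

Consider the exact sequences
\[
0\to\OO_X((i-1)E)\to\OO_X(iE)\to\OO_E(iE)\to0 .
\]
Starting from $H^1(\OO_X)=0$, they give $H^1(\OO_X(iE))=0$ for $0\le i<m$, and then $h^0(mE)=2$. Since $\gamma\cdot E=0$, this contradicts Lemma~\ref{nopencil}(ii).

Therefore $d=1$. Together with Lemma~\ref{basic}, this proves Theorem~\ref{thm}.

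\begin{thebibliography}{99}

\bibitem{AHH} M.~J. Ablowitz, R. Halburd and B. Herbst, \emph{On the extension of the Painlev\'e property to difference equations}, Nonlinearity \textbf{13} (2000), 889--905.

\bibitem{Ar} M. Artin, \emph{Algebraization of formal moduli II}, Ann. of Math. \textbf{91} (1970), 88--135.

\bibitem{BV} M.~P. Bellon and C.-M. Viallet, \emph{Algebraic entropy}, Comm. Math. Phys. \textbf{204} (1999), 425--437.

\bibitem{GVF} I. Ben Yaacov, P. Destic, E. Hrushovski and M. Szachniewicz, \emph{Globally valued fields: foundations}, preprint, 2024.

\bibitem{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. \textbf{141} (2008), 519--538.

\bibitem{Br} M. Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem{Bu} A. Buium, \emph{Differential function fields and moduli of algebraic varieties}, Lecture Notes in Math. 1226, Springer, 1986.

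\bibitem{Ca} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. \textbf{174} (2011), 299--340.

\bibitem{DF} J. Diller and C. Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. \textbf{123} (2001), 1135--1169.

\bibitem{GO} A.~A. Goldberg and I.~V. Ostrovskii, \emph{Value distribution of meromorphic functions}, Amer. Math. Soc., 2008.

\bibitem{GKP} D. Greb, S. Kebekus and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016), 536--570.

\bibitem{HK} R.~G. Halburd and R.~J. Korhonen, \emph{Finite-order meromorphic solutions and the discrete Painlev\'e equations}, Proc. London Math. Soc. \textbf{94} (2007), 443--474.

\bibitem{HKT} R. Halburd, R. Korhonen and K. Tohge, \emph{Holomorphic curves with shift-invariant hyperplane preimages}, Trans. Amer. Math. Soc. \textbf{366} (2014), 4267--4298.

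\bibitem{KPR} S.~R. Kaschner, R.~A. P\'erez and R.~K.~W. Roeder, \emph{Examples of rational maps of $\mathbb{CP}^2$ with equal dynamical degrees and no invariant foliation}, arXiv:1309.4364.

\bibitem{KZ} R. Korhonen and Y. Zhang, \emph{Existence of meromorphic solutions of first order difference equations}, arXiv:1708.07647.

\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Ma} J. Malmquist, \emph{Sur les fonctions \`a un nombre fini de branches d\'efinies par les \'equations diff\'erentielles du premier ordre}, Acta Math. \textbf{36} (1913), 297--343.

\bibitem{Mase} T. Mase, \emph{Studies on spaces of initial conditions for nonautonomous mappings of the plane}, arXiv:1702.05884.

\bibitem{Mc} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES \textbf{87} (1998), 121--174.

\bibitem{MP} M. McQuillan and D. Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. \textbf{95} (2013), 279--319.

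\bibitem{Mi} Y. Miyaoka, \emph{The orbibundle Miyaoka--Yau--Sakai inequality and an effective Bogomolov--McQuillan theorem}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 403--417.

\bibitem{RR} J.~C. Rebelo and H. Reis, \emph{On resolution of 1-dimensional foliations on 3-manifolds}, arXiv:1712.10286.

\bibitem{Se1} A. Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966), 167--173.

\bibitem{Se2} A. Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967), 22--42.

\bibitem{St} N. Steinmetz, \emph{Eigenschaften eindeutiger L\"osungen gew\"ohnlicher Differentialgleichungen im Komplexen}, Dissertation, Karlsruhe, 1978.

\bibitem{Ya} N. Yanagihara, \emph{Meromorphic solutions of some difference equations}, Funkcial. Ekvac. \textbf{23} (1980), 309--326.

\bibitem{Yu} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. \textbf{173} (2008), 603--649.

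\bibitem{ZK} Y. Zhang and R. Korhonen, \emph{A Malmquist--Steinmetz theorem for difference equations}, arXiv:2108.06085.

\end{thebibliography}

\end{document}
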